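\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Ot}{\mathrm{O}(2)}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\tn}{\widetilde{\nabla}}

\title{Holonomy $G_2$ Metrics on Unfoldings of Type $D$ Singularities via Torus Quotients}
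\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the seven-dimensional cone obtained by unfolding a $D_N$ singularity to an $A_{N-1}$ singularity carries a cone metric with holonomy $G_2$ for all sufficiently large $N$, as predicted by Acharya and Witten. This is the cone which they proposed as the source of chiral matter in the antisymmetric representation of $\SU(N)$. We also prove their prediction for the unfolding of $D_{k+m}$ to $A_{k-1}+D_m$ whenever $m/k$ is sufficiently small, and we describe the topology of the links of these cones.
\end{abstract}

\maketitle

\section{Introduction}

In \cite[Section 2.3]{AW}, Acharya and Witten attach to each node of a simply laced Dynkin diagram a seven-dimensional cone, which we call its \textit{unfolding}. This is the total space of a three-parameter family of hyperk\"ahler deformations of the corresponding Kleinian singularity. On the basis of duality with the heterotic string, they predict that it carries a cone metric with holonomy $G_2$. The prediction matters because these are the singularities through which $M$-theory is expected to produce the chiral matter of grand unified theories. In this article, we prove it for a two-parameter family of nodes in type $D$.

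Let $\Gamma\subset \SU(2)$ be a finite subgroup, and let $\mathfrak{h}$ be the real Cartan subalgebra of the associated root system. Kronheimer \cite{Kro} constructs a quaternionic representation $\mathbb{M}$ of a compact group $G$, with hyperk\"ahler moment map $\mu$, whose central levels are parametrized by $\mathfrak{h}\otimes\R^3$ and for which $\mu^{-1}(0)/G=\C^2/\Gamma$. If $\varpi\in\mathfrak{h}$ is the fundamental coweight of a node, the unfolding is
\[
\mu^{-1}(\varpi\otimes\R^3)/G\longrightarrow\R^3 .
\]
It is the cone over a compact six-dimensional orbifold, its \textit{link}, which is cut out by the unit sphere of $\mathbb{M}$. The group $\SU(2)$ of unit quaternions acts on the link, and rotates $\R^3$.

\subsection{The main result}
We label the nodes of the diagram $D_N$ by pairs $(k,m)$ with $k+m=N$ and $m\neq1$, in such a way that removing the node leaves $A_{k-1}+D_m$. Here $D_3=A_3$, $D_2=A_1+A_1$ and $D_0$ is empty, so that $m=0$ refers to either spinor node. Let $\Lambda_{k,m}$ denote the corresponding link.

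If $m=2$, the node is trivalent and the link is a finite quotient of $\CP^3$. The Bryant--Salamon cone \cite{BS} then provides the metric, as observed in \cite{BB}. We know of no earlier construction for the other nodes of type $D$. Our main result is the following.

\begin{Theorem}\label{Main}
There is a constant $c>0$ with the following property. Assume that $m=0$ or $m\geq3$, and that $m+1\leq ck$. Then $\Lambda_{k,m}$ admits a smooth orbifold metric whose Riemannian cone has holonomy equal to $G_2$. This metric is strictly nearly K\"ahler and is not locally homogeneous.
\end{Theorem}

The case $m=0$ is one of the examples singled out in \cite{AW}, where it is argued to give a chiral multiplet in the representation $\Lambda^2\C^N$ of $\SU(N)$.

\begin{Corollary}
For all but finitely many $N$, the unfolding of $D_N$ to $A_{N-1}$ carries a cone metric with holonomy $G_2$.
\end{Corollary}

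Theorem \ref{Main} does not settle the whole of the prediction. The constant $c$ comes from a compactness argument, so we cannot decide any particular small case, such as $N=5$. We say nothing about the remaining nodes of type $D$, or about types $A$ and $E$.

\subsection{The topology of the link}
Acharya and Witten remark that it is not clear how to describe these spaces topologically. Our first step is such a description. In Section \ref{SecGeometry} we consider one seven-manifold $\cP$ with an action of a two-torus. The quotient of $\cP$ by a coordinate circle is a dense open subset of $\CP^3$. We divide instead by the kernel of the character $(k,q)$ and by an involution, and we close up the result with a product $S^2\times W_q$. Here $W_q$ is a finite quotient of Taub--NUT space if $q>0$, and is the Atiyah--Hitchin manifold if $q=-4$. This gives a compact orbifold $L_{k,q}$.

\begin{Theorem}\label{Topology}
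Assume that $k\geq5$, that $m=0$ or $m\geq 3$, and that $q=2m-4$. Then there is an $\SU(2)$-equivariant diffeomorphism of orbifolds $\Lambda_{k,m}\cong L_{k,q}$.
\end{Theorem}

When $q/k$ is small, the two subgroups of the torus have almost the same Lie algebra. Most of $L_{k,q}$ therefore inherits an $\SU(3)$-structure which is locally close to the nearly K\"ahler structure of $\CP^3$. We correct the underlying metric to an Einstein metric, and then show by a second compactness argument that its cone has a parallel spinor. We do not claim that the resulting metric is $\SU(2)$-invariant.

\subsection{Relation to earlier work}
The description of $L_{k,q}$ is a precise form of the picture of D6-branes meeting an O6-plane; see \cite{AtW,BB,CSU}. Passing between two circle quotients of a torus bundle is a case of the twist construction \cite{Swa}. The idea of completing a circle bundle modulo an involution by dihedral ALF spaces is due to Sen \cite{Sen}, and was carried out on the K3 surface by Foscolo \cite{Fos}. The closest work in method that we know of is the recent preprint \cite{Glue}, on gluing nearly K\"ahler and nearly parallel $G_2$-structures, which glues in a family of Atiyah--Hitchin manifolds parametrized by a torus. We do not use its results. The idea that a special spinor persists under Einstein deformations when a twisted Dirac operator has no unexpected kernel goes back to Wang \cite{Wan}.

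\section{Notation}

\subsection{Notation for Cones}\label{SecCones}
All Laplacians have non-negative leading part. We write $\nabla^*\nabla+\mathcal{R}$ for the standard Laplacian on a bundle of tensors or spinors \cite{SW}. It is the Hodge Laplacian $\Delta$ on forms and the Lichnerowicz Laplacian $\Delta_L$ on symmetric tensors, and it commutes with parallel bundle maps. On a Ricci-flat spin manifold with spinor bundle $\Sp$ and Dirac operator $D$, the twisted Dirac operator $D_T$ on $T^*\otimes\Sp$ satisfies
\begin{equation}\label{Twisted}
D_T^2=\nabla^*\nabla+\mathcal{R},\qquad D_T\nabla\Psi=\nabla D\Psi;
\end{equation}
see \cite{Wan,HS}.

Let $(L,g)$ be a six-dimensional Riemannian orbifold, and let $C(L)$ be its cone, with metric $dR^2+R^2g$. A tensor or spinor $u$ on $C(L)$ has \textit{degree} $\lambda$ if $\nabla_{R\partial_R}u=\lambda u$. We identify it with its restriction to $L=\{R=1\}$. If $\tn$ is the restriction to $L$ of the connection of the cone, then along $L$
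\begin{equation}\label{ConeLaplacian}
\nabla^*\nabla u=\tn^*\tn u-\lambda(\lambda+5)u .
\end{equation}
When $\Ric(g)=5g$ the cone is Ricci-flat, and $D_T^2$ acts on sections of degree $\lambda$ by the operator
\[
P_\lambda:=\tn^*\tn+\mathcal{R}-\lambda(\lambda+5).
\]

An $\SU(3)$-structure $\sigma=(\omega,\Omega)$ on $L$ determines a metric, a spin structure, and a unit spinor $\psi_\sigma$ of degree zero on $C(L)$. The structure is strictly nearly K\"ahler, normalized so that $\Ric=5g$, precisely when $\psi_\sigma$ is parallel \cite{Bar}.

\subsection{Reminders on ALF Spaces}\label{SecALF}
Let $V$ be a positive function on an open subset of $\R^3$, and let $\theta$ be a connection form on a circle bundle over it with $d\theta=*dV$. The Gibbons--Hawking ansatz is the hyperk\"ahler structure
\[
g=V|dx|^2+V^{-1}\theta^2,\qquad \omega_1=dx_1\wedge\theta+V\,dx_2\wedge dx_3,
\]
with $\omega_2,\omega_3$ obtained by cyclic permutation.

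We give $\C^2$ the flat hyperk\"ahler structure whose complex structures come from the standard action of $\mathfrak{su}(2)$. The scalars $\U(1)$ and the quaternionic structure $j$ are triholomorphic, and commute with $\SU(2)$. Let $\nu\colon\C^2\to\R^3$ be the moment map of the scalars, so that $|\nu(v)|=|v|^2/2$, and let $A$ be the standard connection form on $S^3\to S^2$. Then $\nu\circ j=-\nu$ and $j^*A=-A$. The flat structure is given by $x=\nu$, $V=1/(2|x|)$ and $\theta=A$. For even $n>0$, let $\Gamma_n$ be the group of order $2n$ generated by $j$ and the $n$-th roots of unity.

\textit{Taub--NUT space} is $\C^2$ with $V=1+1/(2|x|)$ and $\theta=A$. For even $q>0$, we let $W_q$ be its quotient by $\Gamma_q$.

We let $W_{-4}$ be the \textit{Atiyah--Hitchin manifold}, and recall the following facts from \cite{AH,GM}; see also \cite[Section 3]{Fos}. It is a complete hyperk\"ahler manifold with fundamental group $\Z/2$. The group $\SO(3)$ acts on it isometrically, rotating the $\omega_i$. One orbit is $\mathbb{RP}^2$ and the others are three-dimensional. Its end is equivariantly diffeomorphic to that of $\C^2/\Gamma_4$, and there the hyperk\"ahler structure is given by $V=1-1/(2|x|)$ and $\theta=-A$, up to an error which decays exponentially with all derivatives.

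We write $\tW$ for either Taub--NUT space or the Atiyah--Hitchin manifold. A section on $\tW$, or on a product with $\tW$, is \textit{even} if it is $j$-invariant in the first case; in the second case this is no condition. Fix a smooth invariant function $\varrho\geq1$ on $\tW$ which equals $|x|$ outside a compact set. Then $|\Rm|=O(\varrho^{-3})$ and the volume growth is cubic. After unwrapping the circle fibres, $\tW$ has bounded geometry at the scale $\varrho$, so interior elliptic estimates hold at this scale.

\begin{Lemma}\label{NoASD}
Let $\beta$ be an even anti-self-dual form on $\tW$ with $\Delta\beta=0$ and $|\beta|=O(\varrho^{-3/4})$. Then $\beta=0$.
\end{Lemma}

\begin{proof}
Interior estimates give $|\nabla\beta|=O(\varrho^{-7/4})$. The boundary term in an integration by parts is therefore $O(\varrho^{-1/2})$, and so $\beta$ is closed and coclosed.

We next show that $\beta\in L^2$. The refined Kato inequality $|\nabla\beta|^2\geq\frac32|d|\beta||^2$ of \cite{Sea} and the Bochner formula show that $f:=|\beta|^{1/2}$ satisfies $\Delta f\leq C\varrho^{-3}f$ wherever $f>0$. For $0<\eta<1$ we have $\Delta\varrho^{-\eta}>C\varrho^{-3-\eta}$ when $\varrho$ is large. Hence there is a fixed neighbourhood of infinity on which, for every $\kappa>0$, the function $f/(\varrho^{-7/8}+\kappa\varrho^{-1/4})$ has no positive interior maximum. This function tends to zero at infinity. Letting $\kappa\to0$, we obtain $|\beta|=O(\varrho^{-7/4})$, and so $\beta\in L^2$.

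By \cite[Sections 3.1 and 4.2]{Hit}, the space of $L^2$ harmonic forms is one-dimensional both on Taub--NUT space and on the double cover of the Atiyah--Hitchin manifold. In the first case it is spanned by $d(V^{-1}A)$, on which $j$ acts by $-1$. In the second case the generator restricts to a non-zero multiple of the area form of the two-sphere covering $\mathbb{RP}^2$, so the deck transformation acts on it by $-1$. In both cases $\beta=0$.
\end{proof}

\subsection{Reminders on the Nearly K\"ahler $\CP^3$}\label{SecCP3}
Let $M=\mathbb{P}(\C^2\oplus\C^2)$, with points $[z:w]$. The complex symplectic form $z^tw'-w^tz'$ defines a subgroup $\mathrm{Sp}(2)\subset\SU(4)$, and we let $\sigma_0$ be the corresponding homogeneous nearly K\"ahler structure, with metric $g_0$. We need three facts.
\begin{enumerate}
\item[(A)] The cone $C(M)$ has holonomy $G_2$ \cite{BS}.
\item[(B)] There is no non-zero trace-free, divergence-free symmetric tensor $h$ on $M$ with $\Delta_Lh=10h$ \cite{MS11}; see also \cite{Sch}.
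\item[(C)] On functions and on coclosed primitive $(1,1)$-forms, $\Delta$ is the Casimir operator of $\SO(5)$, normalized to be $12$ on the adjoint representation \cite{MS10}. Its eigenvalues therefore have the form $2a(a+3)+2b(b+1)$ with integers $a\geq b\geq0$. In particular, none of $2$, $6$, $10$ is an eigenvalue.
\end{enumerate}

There are two commuting actions on $M$. The first is the action of $\SO(3)$ by unitary combinations of $z$ and $w$, which preserves $\sigma_0$. It contains the subgroup $\Ot$ generated by
\[
e^{it}\cdot[z:w]=[e^{it}z:w],\qquad \tau[z:w]=[w:z].
\]
Let $K$ be the vector field generating this circle. The second action is the diagonal action of $\SU(2)$ on $z$ and $w$. It does not preserve $\sigma_0$, and we use it only for topology.

Set
\[
x=\tfrac12(\nu(z)-\nu(w)),\qquad \zeta=\tfrac12(\nu(z)+\nu(w)).
\]
The pair $(x,\zeta)$ is defined on $M$ up to a positive scalar. Where $\zeta\neq0$ we normalize it by $|\zeta|=1$, and write $y\in S^2$ for $\zeta$. A fibre of $y$ is the hyperk\"ahler quotient of $\C^2\oplus\C^2$ by the scalars at level $2y$. This is Eguchi--Hanson space, with
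\[
V=\frac{1}{2|x-y|}+\frac1{2|x+y|}
\]
and a connection form $\theta_{\mathrm{EH}}$ satisfying $\theta_{\mathrm{EH}}(K)=1$. The group $\SO(3)$ acts on it triholomorphically.

Let $Q=\{x=0\}$, a submanifold of codimension three, and let $t$ be the argument of the Hermitian product $\bar w^tz$. Then $(y,x,t)$ identifies the neighbourhood $\{|x|<1/2\}$ of $Q$, which we call the \textit{tube}, with $S^2\times B^3\times S^1$. In these coordinates
\[
K=\partial_t,\qquad \tau(y,x,t)=(y,-x,-t),
\]
and $\SU(2)$ rotates $y$ and $x$ and fixes $t$. We fix a smooth positive $\Ot$-invariant function $r$ on $M\setminus Q$ which equals $|x|$ on the tube and is at least $1/2$ elsewhere. Let $\bar\omega_1=dx_1\wedge dt+dx_2\wedge dx_3$, and define $\bar\omega_2,\bar\omega_3$ cyclically.

\begin{Lemma}\label{NormalForm}
After pulling back $\sigma_0$ by an $\Ot$-equivariant diffeomorphism of $M$, it agrees at each point of $Q$ with an $\SU(3)$-structure $\bar\sigma$ on the tube of the form
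\[
\bar\omega=\omega_{S^2}+\sum_i a_i\,\bar\omega_i,\qquad \bar\Omega=\sum_ib_i\wedge\bar\omega_i,\qquad \bar g=g_{S^2}+\ell^2(|dx|^2+dt^2).
\]
Here $g_{S^2}$ is a metric on $S^2$ with area form $\omega_{S^2}$, the $a_i$ and $\ell>0$ are functions on $S^2$, and the $b_i$ are complex one-forms on $S^2$.
\end{Lemma}

\begin{proof}
By circle invariance it suffices to work along $\Sigma=\{x=0,\ t=0\}$. The involution $\tau$ acts by $1$ on $T\Sigma$ and by $-1$ on the span $\mathcal{N}$ of $\partial_t$ and the $\partial_{x_i}$. Hence these are orthogonal complex subspaces for $\sigma_0$.

We claim that the complex orientation of $\mathcal{N}$ is the one for which the $\bar\omega_i$ are self-dual. The latter is the hyperk\"ahler orientation of the Eguchi--Hanson fibre, whose tangent space is $\mathcal{N}$. The circle in $\SO(3)$ containing $\tau$ fixes $\Sigma$ pointwise and acts freely on $\mathcal{N}\setminus0$. It preserves both $\sigma_0$ and the hyperk\"ahler structure of the fibre, so it has weights $(1,-1)$ for either complex structure. Therefore the complex structure given by its generator induces the opposite of both orientations, which proves the claim.

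Let $\ell=|K|$. There is a unique map $(x,t)\mapsto(B(y)x,\ t+b(y)\cdot x)$, with $B(y)$ symmetric and positive definite, which pulls $g_0|_{\mathcal{N}}$ back to $\ell^2(|dx|^2+dt^2)$. Near $Q$, this map is $\Ot$-equivariantly isotopic to the identity by linear interpolation. Its germ therefore extends to an equivariant diffeomorphism of $M$, and we pull back by this. Now $\omega|_{\mathcal{N}}$, and the real and imaginary parts of the contraction of $\Omega$ with any vector of $T\Sigma$, are self-dual forms on $\mathcal{N}$. By the claim, they are combinations of the $\bar\omega_i$.
\end{proof}

From now on $\sigma_0$ denotes this pullback.

\section{Geometry of $L_{k,q}$}\label{SecGeometry}

In this section, $k$ is a positive integer and $q$ is either $-4$ or a positive even integer.

\subsection{A Family of Torus Quotients}\label{SecQuotients}
Let
\[
\cP=\{(p,v)\in(M\setminus Q)\times S^3 : \nu(v)\text{ is a positive multiple of }x(p)\}.
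\]
This is a circle bundle over $M\setminus Q$ with connection form $A$. A two-torus acts by $(e^{ia},e^{ib})\cdot(p,v)=(e^{ia}\cdot p,e^{ib}v)$. The map $\hat\tau(p,v)=(\tau p,jv)$ normalizes the torus, acts on it by inversion, and has square $(1,-1)$. Set
\[
H=\{(e^{ia},e^{ib}) : ka+qb\in2\pi\Z\},\qquad L^\circ=\cP/\langle H,\hat\tau\rangle .
\]
Since $q$ is even, $\hat\tau$ induces an involution of $\cP/H$, and this is free because it reverses $x$. The group $H$ acts freely except over the zeros of $K$, where its stabilizer is $\Z/k$. Hence $L^\circ$ is an orbifold with one two-sphere of $A_{k-1}$ singularities. The diagonal action of $\SU(2)$ descends to $L^\circ$.

Over the tube, we can use $H$ to set $t=0$, and the residual group is $\Gamma_{|q|}$. This identifies the end of $L^\circ$ with $S^2\times(0,1/2)\times S^3/\Gamma_{|q|}$. Write $x'$ for the Gibbons--Hawking coordinate on the end of $W_q$. We define $L_{k,q}$ by truncating $L^\circ$ and $S^2\times W_q$ and identifying them over an annulus by $x=\eps x'$. Up to $\SU(2)$-equivariant diffeomorphism, the result is independent of the small number $\eps>0$.

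We will use the following charts. Cover $S^2$ by two fixed discs, and choose sections of $S^3\to S^2$ over their closures. Let $M'\subset M\setminus Q$ be the preimage of either disc under $x/|x|$. We obtain a section $M'\to\cP$, and hence a map $M'\to L^\circ$ which is a local diffeomorphism in orbifold charts. Let $\mathsf{a}$ be the pullback of $A$ by this section. Then $\mathsf{a}(K)=0$ and $|\nabla^i\mathsf{a}|\leq C_ir^{-1-i}$. Setting $t=0$ multiplies $v$ by $e^{ikt/q}$. Therefore, in these charts,
\begin{equation}\label{Connection}
\text{the form $A$ on the end of $W_q$ becomes }\ \mathsf{a}+\tfrac kq\,dt .
\end{equation}

\subsection{Identification with the Link}
We prove Theorem \ref{Topology} after the following lemma. Let $N\geq5$, let $\Gamma$ be binary dihedral of order $4(N-2)$, and let $\U(1)\subset\SU(2)$ be the stabilizer of $e_1\in\R^3$.

\begin{Lemma}\label{Fibre}
For $i=1,2$, let $Z_i$ be a compact six-dimensional $\SU(2)$-orbifold with a smooth equivariant map $\zeta_i\colon Z_i\to\R^3$. Assume that $0$ is a regular value, and that $\zeta_i^{-1}(0)$ is an orbit $\SU(2)/\Gamma$ of smooth points. Set $Y_i=\zeta_i^{-1}([\eta,\infty)e_1)$ for small $\eta>0$. If $Y_1$ and $Y_2$ are $\U(1)$-equivariantly diffeomorphic, then $Z_1$ and $Z_2$ are $\SU(2)$-equivariantly diffeomorphic.
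\end{Lemma}

\begin{proof}
An equivariant tubular neighbourhood of $\zeta_i^{-1}(0)$ gives a decomposition
\[
Z_i=\big(\SU(2)/\Gamma\times D^3\big)\cup\big(\SU(2)\times_{\U(1)}Y_i\big),\qquad\partial Y_i=\SU(2)/\Gamma .
\]
It therefore suffices to show that each $\U(1)$-equivariant diffeomorphism $\phi$ of $\SU(2)/\Gamma$ is equivariantly isotopic to a right translation by an element of the normalizer of $\Gamma$.

The quotient by $\U(1)$ is a sphere with cone points of orders $2$, $2$ and $N-2$. The map induced by $\phi$ preserves its orientation, since the Euler number of the Seifert fibration is non-zero. The normalizer contains an element exchanging the two points of order two, so we may assume that this map fixes all three cone points. It is then isotopic to the identity. After lifting the isotopy, $\phi$ is given by a map from the sphere to the circle, and such a map is null-homotopic.
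\end{proof}

\begin{proof}[Proof of Theorem \ref{Topology}]
We first check that both orbifolds are as in Lemma \ref{Fibre}, with $N=k+m$. For $\Lambda_{k,m}$ this holds because $G$ acts freely on $\mu^{-1}(0)\setminus0$. After rescaling, the orbifold $Y_1$ is a large sublevel set of the norm on
\[
X:=\mu^{-1}(\varpi\otimes e_1)/G .
\]
The squared norm is a multiple of the moment map for $\U(1)$. In its first complex structure, $X$ is the partial resolution of $\C^2/\Gamma$ which extracts the curve of the given node \cite{Kro,CS}, and $\U(1)$ acts by the lift of scalar multiplication.

For $L_{k,q}$ we use the map $\zeta$, normalized so that it is smooth and equals $y$ on $S^2\times W_q$. The points of $\cP$ with $\zeta=0$ are the pairs $([e^{is}v:jv],v)$, and the torus acts on them by $(s,v)\mapsto(s+a-2b,e^{ib}v)$. Using $H$ to set $s=0$, we find that $\zeta^{-1}(0)\cong S^3/\Gamma_{2k+q}$. This is the required orbit, since $2k+q=2(N-2)$.

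Let $Y$ be the fibre $\{y=e_1\}$ of $L_{k,q}$, so that $Y_2$ is the part of $Y$ over a large ball in the variable $x$. Away from the core of $W_q$, it is the quotient by $\hat\tau$ of a circle fibration over $\R^3\setminus0$ with connection form $\theta=k\theta_{\mathrm{EH}}+qA$. This satisfies $d\theta=*dV$ for
\begin{equation}\label{Potential}
V=\frac{k}{2|x-e_1|}+\frac{q}{2|x|}+\frac{k}{2|x+e_1|}.
\end{equation}

Assume first that $m\geq3$, so that $q>0$. The Gibbons--Hawking orbifold of \eqref{Potential}, in its first complex structure, is a toric crepant partial resolution of the $A_{2k+q-1}$ singularity. Its exceptional curves lie over the two segments joining $0$ to $\pm e_1$. The involution $\hat\tau$ is triholomorphic and exchanges them. Hence $Y$ is a crepant partial resolution of $\C^2/\Gamma$ with one exceptional curve and with singular points of types $A_{k-1}$ and $D_m$. These types determine the node. The circle $\U(1)$ acts through the torus and commutes with $\hat\tau$, so it lifts scalar multiplication. Thus $Y\cong X$ equivariantly. The boundaries of $Y_1$ and $Y_2$ are both cross-sections of the flow by real scalars near infinity, and so $Y_1\cong Y_2$.

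Now assume that $m=0$, so that $k=N$ and $q=-4$. We measure weights with respect to $\SO(2)=\U(1)/\pm1$. On the minimal resolution of $\C^2/\Gamma$, the trivalent curve is fixed. The successive isolated fixed points along a leg have weights $(-1,2),(-2,3),\dots$, and the legs have lengths $1$, $1$ and $N-3$. To obtain $X$ we contract all the curves except one short leg. The moment map of $X$ is therefore a proper invariant Morse function with exactly two critical points:
\begin{enumerate}
\item a minimum at a singular point $\{u_1u_2=u_3^N\}$, where $u_1,u_2,u_3$ have weights $2,N-2,1$;
\item a smooth point of index two with weights $(-1,2)$, whose descending disc has weight $-1$.
\end{enumerate}
These data, taken with orientations, determine the large sublevel sets. Indeed, such a set is obtained from a ball in $\C^2/(\Z/N)$ by attaching an equivariant two-handle along a free orbit. Any two free orbits are equivariantly isotopic, and the oriented equivariant framings of a free orbit form a connected space. It therefore suffices to construct a function of the same kind on $Y$.

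Let $f_W$ be the moment map of $\SO(2)$ for $\omega_1$ on $W_{-4}$. The circle has a single fixed point, which lies on $\mathbb{RP}^2$. The weights there are non-zero and have sum $1$, since $\omega_2+i\omega_3$ has weight $1$. One of them is $\pm1$, from the tangent plane of $\mathbb{RP}^2$. Hence they are $(-1,2)$. The Gibbons--Hawking form of the end shows that, up to a constant and an exponentially small error, $f_W$ equals
\[
f_\infty=\tfrac12\big((x'_2)^2+(x'_3)^2\big)-\tfrac12|x'| .
\]
The gradient of $f_\infty$ is bounded away from zero for large $|x'|$. For large $R_0$, we can therefore cut off the error on $R_0\leq|x'|\leq2R_0$ without creating critical points.

Set $p=1/\eps$, so that the singular point of $Y$ lies over $x'=\pm pe_1$. The function
\[
F_p=\tfrac k8\big(|x'-pe_1|+|x'+pe_1|-2p\big)
\]
tends to zero in $C^1$ on compact sets as $p\to\infty$. For large $p$, we can therefore interpolate from $f_\infty$ to $f_\infty+F_p$ on $2R_0\leq|x'|\leq3R_0$, again without critical points. Extending by $f_\infty+F_p$, we obtain a proper invariant function $f$ on $Y$ which increases radially near infinity.

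On $|x'|\geq3R_0$, the derivative of $f$ in the direction away from the axis is positive off the axis. Along the positive axis, its slope is $-1/2$ before $pe_1$ and $k/4-1/2$ after it. Hence the singular point is the only further critical point, and it is a non-degenerate minimum in the orbifold chart. Finally, over the axis $\SO(2)$ rotates the circle fibres with weight
\[
\tfrac12\big(k\operatorname{sgn}(x_1-1)+q\operatorname{sgn}(x_1)+k\operatorname{sgn}(x_1+1)\big).
\]
This equals $-2$ and $N-2$ on the two sides of the singular point. Since the fibre circle acts on $u_1$ and $u_2$ with weights $-1$ and $1$, the weights are those in (1). Thus $Y_1\cong Y_2$, and Lemma \ref{Fibre} completes the proof.
\end{proof}

\subsection{An Approximate Nearly K\"ahler Structure}\label{SecApprox}
From now on we take
\[
\eps=|q|/k,
\]
assume that it is small, and write $L=L_{k,q}$. All constants are independent of $k$ and $q$. In the estimates for structures below, $O(f)$ denotes a tensor whose $i$-th derivative is bounded by $C_ifr^{-i}$ for every $i$.

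The distribution $\ker A$ on $\cP$ is isomorphic to the pullback of $TM$, so it carries the structure $\sigma_0$. This is invariant under the torus and under $\hat\tau$. The distribution is transverse to the generator $\partial_b-(q/k)K$ of $H$. Hence $\sigma_0$ descends to an $\SU(3)$-structure $\sigma_{\mathrm{out}}$ on $L^\circ$. In the charts $M'$, it is the pullback of $\sigma_0$ by the bundle map $\xi\mapsto\xi+(q/k)\mathsf{a}(\xi)K$, which has determinant one. Therefore
\begin{equation}\label{Outer}
\sigma_{\mathrm{out}}=\sigma_0+O(\eps/r).
\end{equation}

Let $\omega^W_i$ be the K\"ahler forms of $W_q$. We define $\sigma_{\mathrm{in}}$ on $S^2\times W_q$ by substituting $\eps^2\omega_i^W$ for $\bar\omega_i$ in the formulas of Lemma \ref{NormalForm}. The two triples are pointwise linearly isomorphic, so this is an $\SU(3)$-structure. Its metric is the warped product $g_{S^2}+\eps^2\ell^2g_W$. By \eqref{Connection}, for either sign of $q$, the connection form $\theta=\pm A$ of $W_q$ satisfies $\eps\theta=dt+(q/k)\mathsf{a}$. Also $V=1+q/(2kr)$, and $\sigma_0=\bar\sigma+O(r)$. Hence, on the tube and for $r/\eps$ large,
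\begin{equation}\label{Neck}
\sigma_{\mathrm{in}}=\bar\sigma+O(\eps/r),\qquad\sigma_{\mathrm{out}}=\bar\sigma+O(r+\eps/r).
\end{equation}

On the region $\eps^{1/2}\leq r\leq2\eps^{1/2}$ we can thus write $\sigma_{\mathrm{out}}=\exp(B)^*\sigma_{\mathrm{in}}$ for a unique small endomorphism $B$ orthogonal to $\mathfrak{su}(3)$, and $B=O(\eps^{1/2})$. Cutting off $B$, we obtain an $\SU(3)$-structure $\sigma_\eps$ on $L$ which equals $\sigma_{\mathrm{in}}$ inside this region and $\sigma_{\mathrm{out}}$ outside it. Let $g_\eps$ be its metric.

Let $\rho\geq\eps$ be the function on $L$ which equals $\eps\varrho$ on $S^2\times W_q$ and $r$ elsewhere. Near each point $p$, the metric $\rho(p)^{-2}g_\eps$ pulls back to a metric on a Euclidean ball of fixed size which is uniformly equivalent to the Euclidean metric, with uniform bounds on all derivatives. To see this, use $S^2\times\tW$ where $\rho/\eps$ is bounded, and use the charts $M'$ elsewhere, unwrapping $t$ on the tube. Fix $0<\alpha<1$. We define $\|u\|_{i,\alpha;\delta}$ to be the supremum over $p$ of $\rho(p)^\delta$ times the scale-invariant $C^{i,\alpha}$ norm of $u$ on this ball. Thus it controls $\rho^{\delta+l}|\nabla^lu|_{g_\eps}$ for $l\leq i$, and Schauder estimates hold uniformly in these norms.

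\begin{Lemma}\label{Error}
We have $|\Rm(g_\eps)|\leq C(1+\eps\rho^{-3})$ and $\|\Ric(g_\eps)-5g_\eps\|_{0,\alpha;11/4}\leq C\eps^{7/8}$.
\end{Lemma}

\begin{proof}
For $\rho\leq\eps^{1/2}$ the metric is a warped product with a fixed base and warping function $\ell$, and with Ricci-flat fibre $\eps^2g_W$. Its curvature is therefore $O(1+\eps\rho^{-3})$ and its Ricci curvature is $O(1)$. For $\rho\geq\eps^{1/2}$ we have $g_\eps=g_0+O(\eps/r)$, by \eqref{Outer} and \eqref{Neck}. Hence there the curvature is $O(1+\eps r^{-3})$, and $\Ric-5g_\eps=O(\eps r^{-3})$. The weighted norm is thus at most $C\eps^{11/8}$ on the first region, and at most $C\eps\sup r^{-1/4}=C\eps^{7/8}$ on the second.
\end{proof}

\section{Linear Theory}

\subsection{Vanishing on $\CP^3$}

\begin{Proposition}\label{OuterVanishing}
The following hold on $M$.
\begin{enumerate}
\item The operator $\Delta_L-10$ is injective on symmetric two-tensors.
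\item The kernel of $D_T$ on $C(M)$ contains no non-zero section of degree $-1$.
\end{enumerate}
\end{Proposition}

We prove this after a lemma. Computations of this kind on $G_2$ cones can be found in \cite{KL}.

\begin{Lemma}\label{Forms}
Let $\beta$ be a non-zero closed and coclosed $p$-form on $C(M)$ of degree $\lambda\in\{-1,-2\}$. Then $\lambda=-2$, and either $\beta$ or $*\beta$ is the pullback of a harmonic two-form on $M$.
\end{Lemma}

\begin{proof}
We may assume that $p\leq3$. Write $\beta=R^{\lambda+p}(R^{-1}dR\wedge a+b)$ with forms $a,b$ on $M$. The equations become
\[
da=(\lambda+p)b,\qquad db=0,\qquad d^*a=0,\qquad d^*b=(\lambda+7-p)a .
\]
Thus $a$ is coexact and $\Delta a=(\lambda+p)(\lambda+7-p)a$.

If $p=0$, then $\lambda b=0$. If $p=1$, the eigenvalue is non-positive, so $a=0$; then $b$ is a harmonic one-form and vanishes. If $p=2$, the eigenvalue is $4$ or $0$, whereas $\Delta\geq5$ on one-forms by the Bochner formula. Hence $a=0$, the form $b$ is harmonic, and $\lambda=-2$.

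Finally, let $p=3$, so that the eigenvalue is $6$ or $2$. The two-form $\gamma=R^{\lambda+3}a$ is coclosed and satisfies $d\gamma=(\lambda+3)\beta$. It is therefore harmonic, and it has degree $\lambda+1\in\{0,-1\}$. Under the parallel splitting $\Lambda^2=\mathfrak{g}_2\oplus T^*$, its second component is a one-form $\xi$ of the same degree with $\nabla^*\nabla\xi=0$. By \eqref{ConeLaplacian} and integration over $M$, the form $\xi$ is parallel, and so it vanishes by (A). Hence $\gamma$ lies in $\mathfrak{g}_2$ and annihilates $\partial_R$, that is, it lies in $\mathfrak{su}(3)$. This says that $a$ is primitive of type $(1,1)$. By (C) we have $a=0$, and so $b=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{OuterVanishing}]
Assume that $\Delta_Lh=10h$. On an Einstein manifold, $\Delta_L$ commutes with the trace and the divergence. By (C), the functions $\operatorname{tr}h$ and $\operatorname{div}\operatorname{div}h$ vanish. Thus $\operatorname{div}h$ is a coclosed one-form with eigenvalue $10$, and so it is dual to a Killing field. Since a divergence is $L^2$-orthogonal to all Killing fields, $\operatorname{div}h=0$. Now (1) follows from (B).

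For (2), the parallel spinor gives a parallel embedding $T^*\to\Sp$. This embeds $T^*\otimes\Sp$ in $\Sp\otimes\Sp\cong\Lambda^{\mathrm{even}}$, and the kernel of $D_T$ in the kernel of $d+d^*$. So let $\gamma_0+\gamma_2+\gamma_4+\gamma_6$ be an even form of degree $-1$ killed by $d+d^*$. Each form $d\gamma_p=-d^*\gamma_{p+2}$ is closed and coclosed, and has degree $-2$. By Lemma \ref{Forms} it vanishes, unless $p=4$ and its Hodge dual is the pullback of a harmonic two-form. But this dual equals $\pm d{*\gamma_6}$, and an exact harmonic form on $M$ is zero. Therefore every $\gamma_p$ is closed and coclosed, and vanishes by Lemma \ref{Forms}.
\end{proof}

\subsection{Vanishing on the Bubble}
The next result is a Liouville theorem for products, similar to the one in the appendix of \cite{Wal}.

\begin{Proposition}\label{InnerVanishing}
Let $u$ be an even section of $\operatorname{Sym}^2T^*$ or of $(\R\oplus T^*)\otimes\Sp$ on $\R^2\times\tW$, where the spin structure and the lift of $j$ come from the hyperk\"ahler structure. If $(\nabla^*\nabla+\mathcal{R})u=0$ and $|u|\leq C\varrho^{-3/4}$, then $u=0$.
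\end{Proposition}

\begin{proof}
The holonomy group is $\SU(2)$. After complexification, both bundles are sums of bundles associated to its irreducible representations of dimension at most three, and this decomposition is compatible with $j$. On the summands of rank one and two we have $\mathcal{R}=0$, since they occur in the tangent bundle and $\Ric=0$. The summands of rank three are copies of the bundle of anti-self-dual forms of $\tW$. Hence the operator is $\Delta_{\R^2}+\Delta_W$, where $\Delta_W$ is a sum of rough Laplacians and Hodge Laplacians on $\tW$. In particular $\Delta_W\geq0$.

Let $s_1,s_2$ be the coordinates on $\R^2$, and let $v=\partial_{s_a}\partial_{s_b}u$. Then $v$ solves the same equation, and interior estimates give $|\nabla^iv|\leq C_i\varrho^{-11/4-i}$. Therefore
\[
e(s)=\int_{\{s\}\times\tW}|v|^2
\]
is a bounded smooth function on $\R^2$, and
\[
\tfrac12(\partial_{s_1}^2+\partial_{s_2}^2)e=\int\big(|\partial_{s_1}v|^2+|\partial_{s_2}v|^2+\langle\Delta_Wv,v\rangle\big)\geq0 .
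\]
A bounded subharmonic function on $\R^2$ is constant, so $v$ is independent of $s$. Thus $u$ is a bounded polynomial in $s$, and is itself independent of $s$. Its components of rank one and two now vanish by the maximum principle, and the others vanish by Lemma \ref{NoASD}.
\end{proof}

\subsection{Compactness}
Consider a sequence of pairs $(k_n,q_n)$ with $\eps_n\to0$, and smooth metrics $g_n=g_{\eps_n}+h_n$ on $L_n$ with $\|h_n\|_{2,\alpha;0}\to0$. We identify the tensors and spinors of $g_n$ with those of $g_{\eps_n}$ by means of the positive square root of $g_{\eps_n}^{-1}g_n$. Let $\mathsf{P}_n$ be one of the following operators:
\begin{enumerate}
\item[(i)] the operator $\Delta_L-10$ of $g_n$;
\item[(ii)] the operator $P_{\lambda_n}$ of $g_n$, where $\Ric(g_n)=5g_n$ and $\lambda_n\to-1$.
\end{enumerate}
Let $\mathsf{P}$ be the operator $\Delta_L-10$, respectively $P_{-1}$, on $M$.

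\begin{Proposition}\label{Compactness}
Let $u_n$ be sections with $\sup\rho^{3/4}|u_n|=1$ and $\|\mathsf{P}_nu_n\|_{0,\alpha;11/4}\to0$. Then a subsequence converges in $C^2_{\mathrm{loc}}$, in the charts $M'$, to a non-zero section $u$ on $M\setminus Q$. This section extends to a smooth solution of $\mathsf{P}u=0$ on $M$.
\end{Proposition}

\begin{proof}
By the Schauder estimates, $\|u_n\|_{2,\alpha;3/4}$ is bounded. Let $p_n$ be a point at which $\rho^{3/4}|u_n|=1$.

We first show that $p_n$ does not lie in the neck $R_1\eps_n\leq\rho\leq r_1$, for suitable constants $R_1$, $r_1$ and all large $n$. In both cases $\mathsf{P}_n$ is the rough Laplacian of a metric connection plus an endomorphism $\mathcal{V}_n$ with $|\mathcal{V}_n|\leq C(1+|\Rm(g_n)|)$. On the neck, Lemma \ref{Error} and \eqref{Neck} give
\[
r^2|\mathcal{V}_n|\leq C\big(r^2+\eps_n/r\big)+o(1),\qquad
\Big|r^{11/4}\Delta r^{-3/4}-\tfrac{3}{16}\ell^{-2}\Big|\leq C\big(r+\eps_n/r\big)+o(1).
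\]
We fix $R_1$ large and $r_1$ small, so that $(\Delta-|\mathcal{V}_n|)r^{-3/4}\geq c_1r^{-11/4}$ on the neck for some $c_1>0$. If $p_n$ were in the neck, then $r^{-3/4}-|u_n|$ would have a local minimum equal to zero at $p_n$. Kato's inequality would then give, at this point,
\[
c_1r^{-11/4}\leq\Delta|u_n|-|\mathcal{V}_n||u_n|\leq|\mathsf{P}_nu_n|=o(1)\,r^{-11/4},
\]
which is impossible.

Suppose next that $\rho(p_n)\leq R_1\eps_n$ along a subsequence. We may assume that $q_n$ has constant sign and that $y(p_n)\to y_\infty$. Lift to $S^2\times\tW$ and multiply the metric by $(\eps_n\ell(y_\infty))^{-2}$. The resulting metrics converge in $C^{2,\alpha}_{\mathrm{loc}}$ to $\R^2\times\tW$, and the $\SU(3)$-structures converge to a parallel one. The connection and the curvature of the cone differ from those of the link by bounded algebraic terms, which disappear under this rescaling. Hence in both cases the rescaled operators converge to the standard Laplacian. The sections $u_n$, rescaled to have pointwise norm $\eps_n^{3/4}|u_n|$, subconverge to an even solution bounded by $\varrho^{-3/4}$. This solution is non-zero at the limit of the points $p_n$, which contradicts Proposition \ref{InnerVanishing}.

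Therefore $r(p_n)\geq r_1$ for large $n$. Pull $u_n$ back to $\cP$. Using $\ker A$, we may view it on each compact set as a section of a fixed bundle pulled back from $M$. A subsequence converges in $C^2_{\mathrm{loc}}$, and the limit is non-zero because the points $p_n$ lift to a compact set. Since $u_n$ is invariant under the flow of $\partial_b-(q_n/k_n)K$, the limit is invariant under the flow of $\partial_b$. It thus descends to a section $u$ on $M\setminus Q$. By \eqref{Outer} we have $\mathsf{P}u=0$, and also $|u|\leq r^{-3/4}$.

Finally, let $\chi_\eta$ be a cut-off function of $r$ which vanishes for $r\leq\eta$ and equals $1$ for $r\geq2\eta$. Since $Q$ has codimension three, every smooth section $\phi$ on $M$ satisfies
\[
\Big|\int_M\langle u,[\mathsf{P},\chi_\eta]\phi\rangle\Big|\leq C\eta^{-3/4}\eta^{-2}\eta^3\longrightarrow0 .
\]
Hence $u$ is a weak solution on $M$, and it is smooth by elliptic regularity.
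\end{proof}

\begin{Corollary}\label{Inverse}
If $\eps$ and $\|h\|_{2,\alpha;0}$ are sufficiently small, with $h$ smooth, then the operator $\Delta_L-10$ of $g_\eps+h$ is an isomorphism $C^{2,\alpha}\to C^{0,\alpha}$, and
\[
\|u\|_{2,\alpha;3/4}\leq C\|(\Delta_L-10)u\|_{0,\alpha;11/4}.
\]
\end{Corollary}

\begin{proof}
By the Schauder estimates, it suffices to bound $\sup\rho^{3/4}|u|$ by the right hand side. If there were no such bound, Proposition \ref{Compactness} would contradict Proposition \ref{OuterVanishing}(1). The operator is elliptic and self-adjoint on a compact orbifold, so injectivity implies surjectivity.
\end{proof}

\section{Proof of Main Theorem}

\subsection{The Einstein Metric}

\begin{Proposition}\label{Einstein}
If $\eps$ is sufficiently small, there is a smooth metric $g=g_\eps+h$ on $L$ with $\Ric(g)=5g$ and $\|h\|_{2,\alpha;0}\leq C\eps^{1/8}$. As $\eps\to0$, it converges smoothly to $g_0$ on compact subsets of the charts $M'$.
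\end{Proposition}

\begin{proof}
For $g=g_\eps+h$, let $\xi=\operatorname{tr}_g(\nabla^g-\nabla^{g_\eps})$ be DeTurck's vector field, and set
\[
\Phi(h)=\Ric(g)-5g-\tfrac12\mathcal{L}_\xi g=\Phi(0)+\tfrac12(\Delta_L-10)h+\mathcal{Q}(h),
\]
where $\Delta_L$ is that of $g_\eps$. The remainder $\mathcal{Q}(h)$ is a sum of contractions of $h\otimes\nabla^2h$, $\nabla h\otimes\nabla h$ and $\Rm\otimes h\otimes h$, with coefficients depending smoothly on $h$. Since $\rho\geq\eps$, we have $\|h\|_{2,\alpha;0}\leq C\eps^{-3/4}\|h\|_{2,\alpha;3/4}$. As long as this is small for both $h$ and $h'$, it follows that
\[
\|\mathcal{Q}(h)-\mathcal{Q}(h')\|_{0,\alpha;11/4}\leq C\eps^{-3/4}\big(\|h\|_{2,\alpha;3/4}+\|h'\|_{2,\alpha;3/4}\big)\|h-h'\|_{2,\alpha;3/4}.
\]
By Lemma \ref{Error} and Corollary \ref{Inverse}, the map $h\mapsto-2(\Delta_L-10)^{-1}(\Phi(0)+\mathcal{Q}(h))$ preserves a ball of radius $C\eps^{7/8}$ for the norm $\|\cdot\|_{2,\alpha;3/4}$, and has Lipschitz constant $O(\eps^{1/8})$ there. Its fixed point solves $\Phi(h)=0$ and satisfies the stated bound. Since the equation is elliptic, $h$ is smooth. Interior estimates and \eqref{Outer} give the smooth convergence.

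It remains to show that $E:=\Ric(g)-5g=\frac12\mathcal{L}_\xi g$ vanishes. By diffeomorphism invariance, the linearization of $g\mapsto\Ric(g)-5g$ at $g$ sends $\mathcal{L}_\xi g=2E$ to $\mathcal{L}_\xi E$. The Bianchi identity gives $\operatorname{div}E=\frac12d\operatorname{tr}E$, and on such tensors the linearization is $\frac12(\Delta_L-10)$, now for the metric $g$ \cite[Theorem 1.174]{Bes}. Hence
\[
(\Delta_L-10)E=\mathcal{L}_\xi E .
\]
Since $\|\xi\|_{1,\alpha;1}\leq C\eps^{1/8}$, Corollary \ref{Inverse} gives $\|E\|_{2,\alpha;3/4}\leq C\eps^{1/8}\|E\|_{2,\alpha;3/4}$. Therefore $E=0$ for small $\eps$.
\end{proof}

\subsection{The Parallel Spinor}

\begin{Proposition}\label{Spinor}
If $\eps$ is sufficiently small, the cone over the metric $g$ of Proposition \ref{Einstein} has a non-zero parallel spinor.
\end{Proposition}

\begin{proof}
We use the spin structure given by $\sigma_\eps$. Write the Dirac operator of the cone as
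\[
D=\partial_R\cdot(\nabla_{\partial_R}-R^{-1}\mathsf{B}).
\]
The operator $\mathsf{B}$ on $L$ is a Dirac operator shifted by a constant, so it is elliptic and self-adjoint. Its eigenspinors with eigenvalue $s$ are the harmonic spinors of degree $s$ on the cone.

We claim that $\mathsf{B}$ has an eigenvalue which tends to zero with $\eps$. Let $\psi$ be the unit spinor of $\sigma_\eps$, viewed as a spinor for $g$, and let $\chi_\eta$ be as in the proof of Proposition \ref{Compactness}. Fix $\eta>0$. In the charts $M'$, on $r\geq\eta$, the pair $(g,\psi)$ converges in $C^1$ to $(g_0,\psi_{\sigma_0})$. Since $\psi_{\sigma_0}$ is parallel, $\mathsf{B}\psi\to0$ uniformly there. On this region the volume of $g_\eps$, between any two levels of $r$, is $1/(2k)$ times the corresponding volume in $M$. Hence the support of $d\chi_\eta$ has relative volume $O(\eta^3)$, and
\[
\limsup_{\eps\to0}\frac{\|\mathsf{B}(\chi_\eta\psi)\|^2_{L^2}}{\|\chi_\eta\psi\|^2_{L^2}}\leq C\eta .
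\]
Since $\eta$ is arbitrary, the claim follows from the spectral theorem.

Suppose now that the proposition fails along a sequence with $\eps_n\to0$. By the claim, there are non-zero harmonic spinors $\Psi_n$ on $C(L_n)$ of degrees $s_n\to0$, and by assumption $\nabla\Psi_n\neq0$. The cones are Ricci-flat, so \eqref{Twisted} gives $D_T\nabla\Psi_n=0$. The section $u_n=\nabla\Psi_n$ has degree $\lambda_n=s_n-1$, and therefore $P_{\lambda_n}u_n=0$. Rescale $\Psi_n$ so that $\sup_{L_n}\rho^{3/4}|u_n|=1$.

Proposition \ref{Compactness} gives a non-zero smooth limit $u$ on $M$. Extend $u$ to $C(M)$ with degree $-1$. The first order equations $D_Tu_n=0$ pass to the limit away from $Q$, and so $D_Tu=0$ everywhere by continuity. This contradicts Proposition \ref{OuterVanishing}(2).
\end{proof}

\subsection{Proof of Main Theorem}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $q=2m-4$. If $m+1\leq ck$, then $\eps=|q|/k\leq4c$ and $k\geq1/c$. Hence, for small $c$, Theorem \ref{Topology} identifies $\Lambda_{k,m}$ with $L_{k,q}$. Propositions \ref{Einstein} and \ref{Spinor} provide a metric $g$ on it whose cone has a non-zero parallel spinor. Thus $g$ is strictly nearly K\"ahler, and the holonomy group of the cone is contained in $G_2$.

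The metric of $C(M)$ is real analytic and has holonomy $G_2$. Hence, at a point over $M\setminus Q$, its curvature and finitely many covariant derivatives of the curvature span a space of endomorphisms of dimension $14$. By the smooth convergence in Proposition \ref{Einstein}, the corresponding space for $C(L)$ has dimension at least $14$ when $c$ is small. This space lies in the holonomy algebra, and so the holonomy group is $G_2$.

Finally, $|\Rm(g)|$ stays bounded on $r\geq1/4$ as $\eps\to0$. Its supremum over $S^2\times W_q$ is of order $\eps^{-2}$, since $\tW$ is not flat and $\|h\|_{2,\alpha;0}\to0$. Therefore $g$ is not locally homogeneous when $c$ is small.
\end{proof}

\end{document}
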